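\documentclass[a4paper,12pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}

\title{\Large\bf Weighted polynomials in several real variables\\
and their extremal functions:\\ The Weierstrass theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
The Weierstrass problem for varying weights asks which functions on a closed set $E\subseteq\R^n$ are uniform limits of weighted polynomials $e^{-mq}p_m$ with $\deg p_m\le m$. We solve it in every dimension when $E$ is $\R^n$ or a convex polyhedron and $q$ is an admissible semiconvex weight, for instance a convex function or a $\mathcal C^2$ function on $\R^n$. The exponents of $p_m$ may be restricted to $mS$, where the convex body $S$ is a lower set. A continuous function is such a limit if and only if it vanishes outside the set where the Siciak-Zakharyuta function $V^{\lambda S}_{E,q}$ equals $q$ for some $\lambda<1$. We also prove Kro\'o's conjecture: on the boundary of any convex body symmetric about the origin, every continuous function is a uniform limit of sums of two homogeneous polynomials.
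\end{abstract}

\section{Introduction}

Let $S\subset\R^n_+$ be compact and convex with non-empty interior. We assume throughout that $S$ is a lower set, so that it contains $[0,s_1]\times\dots\times[0,s_n]$ whenever it contains $s$. Write $\PP^S_m$ for the space spanned by the monomials $z^\alpha$ with $\alpha\in mS\cap\N^n$. The unit simplex $S=\Sigma$ gives the polynomials of degree $\le m$.

By a \emph{weight} on a closed set $E\subseteq\R^n$ we mean a function $q\colon E\to\R\cup\{+\infty\}$ such that $e^{-q}$ is continuous. The Weierstrass problem is to determine the space
$$
\A^S_{E,q}=\{f\,;\ e^{-mq}p_m\to f\text{ uniformly on $E$ for some }p_m\in\PP^S_m,\ m=1,2,\dots\}.
$$

In one variable this question, which goes back to Lorentz and Saff, is one of the origins of weighted potential theory; see Saff and Totik \cite{ST}, Chapter VI. The weights $|x|^a$ were treated by Lubinsky and Saff \cite{LS} and by Lubinsky and Totik \cite{LT}. Totik developed a general theory in \cite{T94} and settled the case of convex weights in \cite{T00}, and Benko \cite{Be} extended it further. Kuijlaars \cite{Ku} showed that the limits are always the continuous functions vanishing on some closed set. The general constructions discretize the equilibrium measure and use the resulting points as zeros of $p_m$, a step with no counterpart in several variables.

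For $n\ge2$ the work known to us concerns special weights, mostly in connection with a conjecture of Kro\'o. It states that every continuous function on the boundary of a convex body symmetric about $0$ is a uniform limit of sums of two homogeneous polynomials. It was proved in the plane by Benko and Kro\'o \cite{BK} and by Varj\'u \cite{Va}, for polytopes in \cite{Va}, and for bodies with a unique supporting hyperplane at every boundary point by Kro\'o and Szabados \cite{KS09}, following results for smoother bodies in \cite{BK,Va}. Related weights on $\R^n$ are studied in \cite{KS19}.

\smallskip
Our answer is stated in terms of the extremal functions of Magn\'usson, Sigur\dh ard\'ottir and Sigur\dh sson \cite{MSS}. Set $H_S(z)=\max_{s\in S}\sum_j s_j\log^+|z_j|$. A weight is \emph{admissible} if $\{q<+\infty\}$ is non-pluripolar in $\C^n$ and $q-H_S\to+\infty$ at infinity in $E$. Let $V^S_{E,q}$ be the supremum of all plurisubharmonic $u$ on $\C^n$ with $u\le H_S+O(1)$ and $u\le q$ on $E$, and let
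$$
\Phi^S_{E,q,m}=\sup\{|p|^{1/m}\,;\ p\in\PP^S_m,\ \|pe^{-mq}\|_E\le1\}.
$$
These functions converge to their supremum $\Phi^S_{E,q}$, by \cite{MSSS}, Proposition 2.2. The Siciak-Zakharyuta theorem, in the form of \cite{MSS}, Theorem 1.1, gives
\begin{equation}\label{SZ}
V^S_{E,q}=\log\Phi^S_{E,q}
\end{equation}
on $(\C^*)^n$ for admissible $q$. For a lower set, both $\PP^S_m$ and the growth condition on $u$ are translation invariant, so \eqref{SZ} holds on all of $\C^n$. It determines the size of weighted polynomials up to a factor $e^{o(m)}$, whereas uniform approximation requires a factor $1+o(1)$.

We call a weight \emph{semiconvex} if every point where it is finite has a neighborhood in $E$ on which $q+M|x|^2$ is, for some $M$, the restriction of a convex function $\R^n\to\R$. Convex functions on $\R^n$ and $\mathcal C^2$ functions are semiconvex, and so are their sums and maxima. We call $x_0\in E$ a \emph{norming point} if
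$$
|p(x_0)|e^{-mq(x_0)}=\|pe^{-mq}\|_E>0\qquad\text{for some }m\ge1\text{ and }p\in\PP^S_m.
$$

\begin{theorem}\label{main}
Let $E$ be $\R^n$ or a closed convex polyhedron with non-empty interior, let $q$ be an admissible semiconvex weight on $E$, and set
$$
\Omega=\bigcup_{0<\lambda<1}\{x\in E\,;\ V^{\lambda S}_{E,q}(x)=q(x)\}.
$$
Then $\A^S_{E,q}$ consists exactly of the continuous functions on $E$ that vanish outside $\Omega$. The set $\Omega$ is open in $E$ and is equal to the set of norming points.
\end{theorem}

Some condition on $q$ is needed. For $q(x)=|x|^a$ on $\R$ with $0<a<1$, the origin is a norming point and lies in $\Omega$, yet every limit vanishes there, see \cite{LT}.

Theorem \ref{main} follows from a pointwise result on general closed sets. We call $x_0\in E$ \emph{movable} if there is a constant $C$ such that for every $a\in E$ near $x_0$ there is an affine map $\tau$ of $\R^n$ with
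$$
\tau(x_0)=a,\qquad \tau(E)\subseteq E,\qquad \|D\tau-I\|\le C|a-x_0|,\qquad \tau^*\PP^S_m\subseteq\PP^S_m\ \text{ for all }m.
$$
Interior points of convex sets are movable, and so are all points of convex polyhedra. If $S$ is a multiple of $\Sigma$, so are all points of Euclidean balls and spheres.

\begin{theorem}\label{local}
Let $q$ be a semiconvex weight on a closed set $E\subseteq\R^n$. Assume either that $q$ is admissible, or that $E$ is compact and $q$ is finite. For $x_0\in E$ with $q(x_0)<+\infty$ consider the conditions
\begin{enumerate}
\item[\bf(i)] $x_0$ is a norming point,
\item[\bf(ii)] $f(x_0)\ne0$ for some $f\in\A^S_{E,q}$,
\item[\bf(iii)] $\log\Phi^S_{E,q,m}(x_0)=q(x_0)+o(1/m)$ as $m\to\infty$,
\item[\bf(iv)] $\log\Phi^{\lambda S}_{E,q}(x_0)=q(x_0)$ for some $\lambda\in\,]0,1[$.
\end{enumerate}
Then {\bf(i)} implies the other three. If $x_0$ is movable, all four are equivalent.
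\end{theorem}

We do not know whether the equivalence holds at all boundary points of an arbitrary convex body. Applied to the unit sphere, the theorem gives the next result, whose last statement is Kro\'o's conjecture.

\begin{theorem}\label{kroo}
Let $n\geq 2$ and let $\varrho\colon\R^n\to\R_+$ satisfy $\varrho(tx)=|t|\varrho(x)$ for $t\in\R$. Assume that $\log\varrho$ is a finite semiconvex weight on the unit sphere, and set $X=\{\varrho=1\}$. An even continuous function on $X$ is a uniform limit of homogeneous polynomials $h_{2m}$ of degree $2m$ if and only if it vanishes outside the set of points where non-constant homogeneous polynomials attain their maximum modulus over $X$.

If $X$ is the boundary of any convex body symmetric about $0$, then for every $f\in\mathcal C(X)$ there are homogeneous polynomials $h_m$ of degree $m$ such that $h_m+h_{m+1}\to f$ uniformly on $X$.
\end{theorem}

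The description by norming points also lets us compute $\Omega$ in examples.

\begin{corollary}\label{radial}
Let $Q$ be an even non-constant convex function on $\R$, and let $[-a,a]$ be the support of its weighted equilibrium measure. Let $\|\cdot\|$ be any norm on $\R^n$ and $q(x)=Q(\|x\|)$. Then $\A^\Sigma_{\R^n,q}$ consists of the continuous functions that vanish for $\|x\|\ge a$.
\end{corollary}

In Section \ref{s2} we show that a polynomial which attains its norm at $x_0$ can be chosen with some degree to spare. In Section \ref{s3} we spend the spare degree on a partition of unity at scale $1/m$. At that scale $q$ is nearly the maximum of a bounded number of smooth minorants. Partitions of unity and supporting functionals are used for smooth bodies in \cite{BK}, and finite maxima are treated in \cite{Va}.

The converse occupies Sections \ref{s4} and \ref{s5}. At a point which is not norming, the Hahn-Banach theorem produces an integro-differential functional of the type described by Courr\`ege \cite{Co}. We apply it by a penalization argument, as in the theory of viscosity solutions \cite{CIL}, in coordinates adapted to $q$.

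\section{Norming points and reduction of the degree}\label{s2}

Until Section \ref{s6} the hypotheses of Theorem \ref{local} are in force. After a translation and the addition of a constant we have $x_0=0$ and $q(0)=0$. We write
$$
\|p\|_m=\|pe^{-mq}\|_E,\qquad q_0=\min_E q\le0,
$$
and fix $k_0\in\N$ with $\Sigma\subseteq k_0S$. Then $\PP^S_m$ contains all polynomials of degree $\le m/k_0$. Convexity gives $\PP^S_j\PP^S_k\subseteq\PP^S_{j+k}$. By taking real and imaginary parts we may work with real functions and real polynomials.

There is a compact set $K\subseteq E$, containing $0$, on which $q$ is finite and such that
\begin{equation}\label{K}
|p|e^{-mq}\le e^{-m}\|pe^{-mq}\|_K\quad\text{on }E\setminus K,\qquad p\in\PP^S_m.
\end{equation}
If $E$ is compact and $q$ is finite, take $K=E$. If $q$ is admissible, take a non-pluripolar compact $K_0\ni0$ in $E$ on which $q$ is finite. By \cite{MSSS}, Proposition 4.5, we have $V^S_{K_0,q}\le H_S+c$ for some $c$, and $K=K_0\cup\{q\le H_S+c+1\}$ will do. In particular, a sequence $e^{-mq}p_m$ that converges uniformly on $K$ converges uniformly on $E$.

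The first lemma is proved by the argument of Kuijlaars \cite{Ku}.

\begin{lemma}\label{SW}
Let $Z$ be the common zero set of $\A^S_{E,q}$. Then $\A^S_{E,q}$ consists of all continuous functions on $E$ that vanish on $Z$.
\end{lemma}

\begin{proof}
The space is closed under uniform limits, and its elements are continuous and vanish outside $K$. Writing $m=\lfloor m/2\rfloor+\lceil m/2\rceil$ shows that it is an algebra. Together with $f$ it contains $e^{-k_0q}f$ and $x_je^{-k_0q}f$ for all $j$. These functions separate any point where $f\neq0$ from every other point. The Stone-Weierstrass theorem now applies.
\end{proof}

Let $T_j$ denote the Chebyshev polynomial of degree $j$.

\begin{lemma}\label{cheb}
Let $A\in\PP^S_m$ and $B\in\PP^S_{m-d}$, where $1\le d\le m$, satisfy $\|A\|_m\le1$ and $\|B\|_m\le1$. Let $j$ be odd with $|B(0)|\ge2\sin(\pi/2j)|A(0)|>0$. Then there is $P\in\PP^S_{jm-d}$ with $\|P\|_{jm}\le1$ and $|P(0)|=|A(0)|^j$.
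\end{lemma}

\begin{proof}
Set $c=\sin(\pi/2j)A(0)/B(0)$, so that $|c|\le\frac12$, and $P=A^jT_j(cB/A)$. Since $T_j$ is odd, every term of $P$ contains a factor $B$, so $P\in\PP^S_{jm-d}$. The bound $|T_j(t)|\le\max\{1,|2t|\}^j$ on $\R$ gives $|P|\le\max\{|A|,|B|\}^j$. Finally, $|T_j(\sin(\pi/2j))|=1$.
\end{proof}

\begin{corollary}\label{spare}
If $0$ is a norming point, then there are $k\ge2$ and $P\in\PP^S_{k-1}$ with $P\ge0$ on $\R^n$ and $P(0)=\|P\|_k=1$.
\end{corollary}

\begin{proof}
Take $A\in\PP^S_m$ with $A(0)=\|A\|_m=1$. Apply the lemma with $B=e^{mq_0}$ and a large $j$, and square the result.
\end{proof}

The loss caused by shrinking $S$ is measured by
$$
\omega(\gamma)=q(0)-\log\Phi^{(1-\gamma)S}_{E,q}(0),\qquad 0<\gamma<1.
$$
This function is non-negative and increasing. Condition {\bf(iv)} says that it vanishes for small $\gamma$.

\begin{proposition}\label{flat}
If {\bf(iii)} holds, then $\omega(\gamma)=O(\gamma^s)$ as $\gamma\to0$, for every integer $s\ge1$.
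\end{proposition}

\begin{proof}
There are $A_m\in\PP^S_m$ with $\|A_m\|_m\le1$ and $A_m(0)\to1$. Set $b=\frac12e^{q_0}$, fix an odd $j$ with $2\sin(\pi/2j)\le b$, and set $J=j^{s-1}$. Choose $m_0\ge2$ such that $A_m(0)^{jJ}\ge\frac12$ for $m\ge m_0-1$. With $m_i=(jJ)^im_0$ and $d_i=J^i$ we construct
$$
B_i\in\PP^S_{m_i-d_i}\quad\text{with}\quad\|B_i\|_{m_i}\le1,\quad |B_i(0)|\ge b.
$$
Take $B_0=e^{q_0}A_{m_0-1}$. Given $B_i$, apply Lemma \ref{cheb} to $A_{m_i}$ and $B_i$, and set $B_{i+1}=P^J$.

For $\gamma_i=d_i/m_i=j^{-i}/m_0$ we obtain $\omega(\gamma_i)\le m_i^{-1}\log(1/b)=O(\gamma_i^s)$. Since $\omega$ is increasing, the claim follows.
\end{proof}

\section{Approximation near a minimum of the weight}\label{s3}

We begin with two lemmas. The first is closely related to Varj\'u's theorem for the cube \cite{Va}. Allowing real exponents makes the proof short.

\begin{lemma}\label{maxl}
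For every $\ell\ge1$ and $\varepsilon>0$ there are finitely many $\theta\in\R^\ell_+$ with $\sum_i\theta_i=1$, and real numbers $c_\theta$, such that
$$
\Big|\sum_\theta c_\theta e^{\scalar\theta s}-e^{\max_is_i}\Big|\le\varepsilon e^{\max_is_i},\qquad s\in\R^\ell.
$$
\end{lemma}

\begin{proof}
Let $Y=\{t\in[0,1]^\ell\,;\ \max_it_i=1\}$. By homogeneity it is enough to show that the functions $t^\theta$, with $0^0=1$, span a dense subspace of $\mathcal C(Y)$. Suppose that a measure $\nu\ne0$ annihilates all of them.

For $I\subseteq\{1,\dots,\ell\}$ let $Y_I$ consist of the $t\in Y$ with $t_i>0$ exactly for $i\in I$. Choose a maximal $I$ with $\nu|_{Y_I}\ne0$. If $\theta$ has support $I$, then $t^\theta$ vanishes on $Y_{I'}$ unless $I'\supseteq I$, and so $\int_{Y_I}t^\theta\,d\nu=0$. Analytic continuation in $\theta$ gives
$$
\int_{Y_I}e^{i\scalar y{\log t}}\,t^\theta\,d\nu(t)=0,\qquad y\in\R^I,\quad\sum_{j\in I}y_j=0.
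$$
The map $t\mapsto\log t$ is a homeomorphism of $Y_I$ onto $\R^I/\R(1,\dots,1)$. Uniqueness for the Fourier transform gives $\nu|_{Y_I}=0$, a contradiction.
\end{proof}

\begin{lemma}\label{jackson}
There is a constant $C$, depending only on $K$, such that for every $d\ge1$ there are finitely many points $x_\nu\in\R^n$ and polynomials $\chi_\nu$ of degree $\le nd$ with
$$
\chi_\nu\ge0,\qquad\sum_\nu\chi_\nu=1,\qquad\sum_\nu|x-x_\nu|\chi_\nu(x)\le C/d\qquad\text{on }K.
$$
\end{lemma}

\begin{proof}
By dilating and taking products we reduce to $K=[-1,1]$. The Jackson kernel $J_d$ is an even non-negative trigonometric polynomial of degree $\le d$, with integral $1$ over a period and $\int_{-\pi}^\pi|t|J_d(t)\,dt\le C/d$. Divide $[0,\pi]$ into $d$ equal intervals $I_\nu$, take $x_\nu\in\cos I_\nu$, and set $\chi_\nu(\cos\theta)=\int_{I_\nu\cup(-I_\nu)}J_d(\theta-t)\,dt$.
\end{proof}

\begin{proposition}\label{approx}
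Let $r\colon K\to[0,+\infty]$ satisfy $r(0)=0$. Assume that for some $M$ the function $r+M|x|^2$ agrees near $0$ with a convex function $\R^n\to\R$. For every $\delta>0$ there is an open ball $U$ centered at $0$ with the following property. For every continuous $f$ on $\R^n$ with support in $U$ there are polynomials $p_m$ of degree $\le\delta m$ such that $e^{-mr}p_m\to f$ uniformly on $K$.
\end{proposition}

\begin{proof}
\emph{Step 1: minorants of low degree.} For $y\in K$ near $0$ there are uniformly bounded vectors $\xi_y$ such that
$$
\phi_y(x)=r(y)+\scalar{\xi_y}{x-y}-M|x-y|^2\le r(x)
$$
for $x$ in a fixed neighborhood of $0$ in $K$. After increasing $M$ we have $\phi_y\le0$ outside that neighborhood, so $\phi_y\le r$ on $K$. Choose $M'>0$ with $|\phi_y|\le M'$ on $K$ for all these $y$.

Choose positive integers $d,k$ with $4d/\delta\le k<d^2/(3M')$, and set $P(s)=2+T_d(1+s/M')$. On $[-M',\infty[$ we have $P\ge1$, and on $[-M',0]$ we have $P\le P(0)$. Moreover $P'(0)/P(0)=d^2/(3M')>k$. Hence $P(s)e^{-ks^+}$ attains its maximum over $[-M',\infty[$ at some $s_0>0$.

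Take $U$ so small that on $K\cap U$ the function $r$ is Lipschitz, $r\le s_0$, and the $\phi_y$ are defined. For $y\in K\cap U$ set
$$
P_y(x)=\frac{e^{kr(y)}}{P(s_0)}\,P\big(\phi_y(x)+s_0-r(y)\big),\qquad g_y=\frac1k\log P_y.
$$
Then $\deg P_y\le2d\le\delta k/2$, and the choice of $s_0$ gives
$$
g_y\le\max\{\phi_y,\,r(y)-s_0\}\le r\quad\text{on }K,\qquad g_y(y)=r(y).
$$
The functions $g_y$ are uniformly bounded and uniformly Lipschitz on $K$.

\emph{Step 2: approximation at scale $1/m$.} Fix $0<\varepsilon<\frac12$. Constants $C$ below do not depend on $\varepsilon$ or $m$. For large $m$, Lemma \ref{jackson} gives $x_\nu$ and $\chi_\nu$ with $\deg\chi_\nu\le\delta m/3$ and
\begin{equation}\label{tail}
\sum_{|x-x_\nu|>1/(\varepsilon m)}\chi_\nu(x)\le C\varepsilon,\qquad x\in K.
\end{equation}
Let $W_\nu=\{x\in K\cap U\,;\ |x-x_\nu|\le1/(\varepsilon m)\}$. We claim that for large $m$ there are polynomials $R_\nu$ of degree $\le2\delta m/3$ with
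\begin{equation}\label{Rnu}
|e^{-mr}R_\nu|\le2\quad\text{on }K,\qquad|e^{-mr}R_\nu-1|\le C\varepsilon\quad\text{on }W_\nu.
\end{equation}

If $W_\nu$ is empty, take $R_\nu=0$. Otherwise choose $y_1,\dots,y_\ell\in W_\nu$ such that each point of $W_\nu$ is within $\varepsilon/m$ of one of them. Allowing repetitions, we can take $\ell$ to depend only on $n$ and $\varepsilon$. The function $g=\max_ig_{y_i}$ satisfies $g\le r$ on $K$ and $g\ge r-C\varepsilon/m$ on $W_\nu$. By Lemma \ref{maxl},
$$
\Big|\sum_\theta c_\theta\prod_iP_{y_i}^{m\theta_i/k}-e^{mg}\Big|\le\varepsilon e^{mg}\quad\text{on }K,
$$
and each product is at most $e^{mg}$.

Split the exponents into integer and fractional parts. The integer parts give a polynomial of degree $\le\delta m/2$. The fractional parts give a function whose logarithm is bounded and Lipschitz on $K$, uniformly in $m$ and $\nu$. By the Arzel\`a-Ascoli and Weierstrass theorems, it can be approximated with relative error at most $\varepsilon/\sum|c_\theta|$ by a polynomial whose degree is bounded independently of $m$ and $\nu$. These replacements give $R_\nu$ with $|R_\nu-e^{mg}|\le2\varepsilon e^{mg}$ on $K$, and \eqref{Rnu} follows.

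\emph{Step 3: summation.} The polynomial $p=\sum_\nu f(x_\nu)\chi_\nu R_\nu$ has degree $\le\delta m$, and on $K$ we have
$$
e^{-mr}p-f=\sum_\nu\chi_\nu\Big(\big(f(x_\nu)-f\big)e^{-mr}R_\nu+f\big(e^{-mr}R_\nu-1\big)\Big).
$$
Fix $x\in K$. By \eqref{tail}, the terms with $|x-x_\nu|>1/(\varepsilon m)$ contribute at most $C\varepsilon\sup|f|$. In the other terms $f(x_\nu)-f(x)\to0$ uniformly, and either $f(x)=0$ or $x\in W_\nu$. So \eqref{Rnu} gives $\|e^{-mr}p-f\|_K\le C\varepsilon\sup|f|+o(1)$ as $m\to\infty$. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\section{A separating functional}\label{s4}

In this section and the next we assume that $0$ is not a norming point. We fix a closed ball $\B\subset\R^n$ centered at $0$ with $K$ in its interior.

On a neighborhood of $K$ in $E$ we can write
\begin{equation}\label{dec}
q=\varphi+\psi_0,\qquad\psi_0(x)=\scalar{\xi_0}x-M|x|^2,
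\end{equation}
where $\varphi$ is convex and Lipschitz on $\R^n$ and $\varphi\ge\varphi(0)=0$. To see this, patch the local semiconvex extensions of $q$ by a smooth partition of unity. The result $\tilde q$ has distributional Hessian bounded below, so $\tilde q+M|x|^2$ is convex for large $M$. Replace it by the supremum of its supporting affine functions at the points of $\B$, and subtract one that supports it at $0$.

\begin{lemma}\label{HB}
There is a continuous linear functional $L$ on $\mathcal C^2(\B)$ such that
\begin{enumerate}
\item[\bf(a)] $L\psi\ge0$ if $\psi\ge\psi(0)$ on $K$, so that in particular $L1=0$,
\item[\bf(b)] $L(\log P)\ge-k$ if $P\in\PP^S_k$ is positive on $\B$,
\item[\bf(c)] $L\psi\le-1$ if $\psi\le q$ on $K$ and $\psi(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\psi\in\mathcal C^2(\B)$ let $N(\psi)$ be the infimum of $k/m$ over all integers $k\ge0$ and $m\ge1$ for which some $P\in\PP^S_k$ satisfies
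$$
0<P\le e^{m\psi}\quad\text{on }K,\qquad P(0)=e^{m\psi(0)}.
$$
Products and powers show that $N$ is subadditive and homogeneous for positive rational factors. Adding a constant to $\psi$ does not change $N(\psi)$.

If $\psi(0)=0$ and $\|\psi\|_{\mathcal C^2}$ is small, then for a suitable small $c$ the polynomial $P=1+\scalar{\nabla\psi(0)}x-c|x|^2$ satisfies $0<P\le1+\psi\le e^\psi$ on $\B$. Hence $N(\psi)\le C\|\psi\|_{\mathcal C^2}$, and $N$ is continuous and sublinear.

The functions $\psi$ in {\bf(c)} form a convex set containing $\psi_0$. Since $0$ is not a norming point, \eqref{K} shows that this set is disjoint from the open convex set $\{N<1\}$. By the Hahn-Banach theorem there is $L$ satisfying {\bf(c)} and $-L\le N$. The latter inequality gives {\bf(a)} and {\bf(b)}.
\end{proof}

We test $L$ on two entire functions, of orders $1$ and $\frac12$. The first is
$$
F_1(t)=1+(\sin t/t)^2.
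$$
For the second, note that $s^{-1}\sin^2s$ has a unique maximum point $s_1$ on $]0,\infty[$, and that it is non-degenerate. Indeed, its logarithm has negative second derivative on $]0,\pi[$, and its values for $s\ge\pi$ are below its value at $\pi/2$. Set
$$
F_{1/2}(t)=1+s^{-4}\sin^8s,\qquad s=s_1\sqrt{1-t/2}.
$$
For $\kappa\in\{1,\frac12\}$ the function $F_\kappa$ is entire, $F_\kappa\ge1$ on $\R$, and $\log|F_\kappa(t)|\le C(1+|t|)^\kappa$ on $\C$. Put
$$
g_\kappa=\log\big(F_\kappa/F_\kappa(0)\big),\qquad\vartheta_1=0,\qquad\vartheta_{1/2}(t)=\sqrt t\,\one_{\{t>2\}}.
$$
Then $g_\kappa(0)=g'_\kappa(0)=0$, $g''_\kappa(0)<0$, and for some $c>0$
\begin{equation}\label{g}
g_\kappa(t)\le-c\min\{t^2,1\}+C\vartheta_\kappa(t),\qquad t\in\R.
\end{equation}

\begin{lemma}\label{entire}
For $\zeta\in\R^n$ and $t_0\in[-1,1]$ we have $L\big(g_\kappa(\scalar\zeta x+t_0)\big)\ge-C(1+|\zeta|)^\kappa$.
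\end{lemma}

\begin{proof}
Let $F(z)=F_\kappa(\sum_j\zeta_jz_j+t_0)$ and let $R$ be the radius of $\B$. On the complex ball of radius $4R$ we have $|F|\le e^T$ with $T=C(1+|\zeta|)^\kappa$. Let $P_j$ be the Taylor polynomial of $F^j$ of degree $d_j=\lceil2j(T+1)\rceil$. The Cauchy estimates give $|P_j-F^j|\le e^{jT}2^{-d_j}\le e^{-j}$ on the complex ball of radius $2R$.

Since $F\ge1$ on $\B$, it follows that $P_jF^{-j}\to1$ and $j^{-1}\log P_j\to\log F$ in $\mathcal C^2(\B)$. Now {\bf(b)} gives $L(\log F)\ge-2k_0(T+1)$.
\end{proof}

\begin{lemma}\label{measure}
There is a positive measure $\mu$ on $K\setminus\{0\}$ with $\int|x|^2\,d\mu<\infty$ such that
\begin{equation}\label{Lq}
L\psi_0+\int\varphi\,d\mu\le-1,
\end{equation}
and such that for every $\psi\in\mathcal C^2(\B)$
\begin{equation}\label{Lmu}
L\psi\le\int\psi\,d\mu\qquad\text{if }\psi(0)=0\text{ and }\psi\le C|x|^2\text{ on $K$ for some }C.
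\end{equation}
\end{lemma}

\begin{proof}
By {\bf(a)}, the restriction of $L$ to functions vanishing near $0$ is given by a positive Radon measure $\mu$ on $K\setminus\{0\}$. Approximate $\varphi$ by smooth functions $\psi$ that vanish near $0$ and satisfy $0\le\psi\le\varphi$. Applying {\bf(c)} to $\psi_0+\psi$ gives \eqref{Lq}.

Suppose that $\psi\ge\psi(0)=0$ on $K$. Then $L\psi\ge L(\chi\psi)$ for every smooth $0\le\chi\le1$ vanishing near $0$, and therefore
\begin{equation}\label{pos}
L\psi\ge\int\psi\,d\mu.
\end{equation}
In particular $\int|x|^2\,d\mu<\infty$.

For $\varepsilon>0$, \eqref{g} shows that $x_i^2+c^{-1}\varepsilon^2g_1(x_i/\varepsilon)\le\chi x_i^2$ for a suitable such $\chi$, and both sides vanish at $0$. By {\bf(a)} and Lemma \ref{entire},
$$
L(x_i^2)\le\int x_i^2\,d\mu+C\varepsilon^2(1+1/\varepsilon).
$$
Letting $\varepsilon\to0$ gives $L(|x|^2)=\int|x|^2\,d\mu$. Now \eqref{Lmu} follows by applying \eqref{pos} to $C|x|^2-\psi$.
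\end{proof}

For a linear function $v(x)=\scalar\zeta x$ we define
$$
b(v)=Lv-\int_{|v|>1}v\,d\mu,\qquad I(v)=|b(v)|+\int\min\{v^2,|v|^{1/4}\}\,d\mu.
$$
For $\kappa=\frac12$, the next lemma controls $I(v)$ by the part of $\mu$ on just one side of a hyperplane. This is what lets us use the convexity of $\varphi$.

\begin{lemma}\label{onesided}
For $\kappa\in\{1,\frac12\}$ we have $I(v)\le CY_\kappa(\zeta)$, where $C$ is independent of $\zeta$ and
$$
Y_\kappa(\zeta)=(1+|\zeta|)^\kappa+\int\vartheta_\kappa(v)\,d\mu.
$$
\end{lemma}

\begin{proof}
Write $g=g_\kappa$ and apply \eqref{Lmu} to $g(v+t_0)-g(t_0)-g'(t_0)v$. With Lemma \ref{entire} this gives
$$
-C(1+|\zeta|)^\kappa\le g'(t_0)b(v)+\int\big(g(v+t_0)-g(t_0)-g'(t_0)v\one_{\{|v|\le1\}}\big)\,d\mu.
$$
For $t_0=0$ we get from \eqref{g} that $\int\min\{v^2,1\}\,d\mu\le CY_\kappa(\zeta)$. For any $|t_0|\le1$ the integrand is at most $C\min\{v^2,1\}+C\vartheta_\kappa(v)$. Two fixed values of $t_0$ at which $g'$ has opposite signs then give $|b(v)|\le CY_\kappa(\zeta)$.

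Let $R\ge1$. Since $K$ is bounded, $\mu\{|v|>R\}=0$ unless $R\le C|\zeta|$. In that range the first estimate, applied to $\zeta/R$, gives
$$
\mu\{|v|>R\}\le CY_\kappa(\zeta/R)\le CR^{-1/2}Y_\kappa(\zeta).
$$
Summing over $R=2^j$ gives $\int_{|v|>1}|v|^{1/4}\,d\mu\le CY_\kappa(\zeta)$.
\end{proof}

\section{The extremal function at a non-norming point}\label{s5}

\begin{proposition}\label{gap}
If $0$ is movable and is not a norming point, then there is $s>0$ such that $\varlimsup_{\gamma\to0}\gamma^{-s}\omega(\gamma)>0$.
\end{proposition}

The idea is as follows. Suppose that a polynomial of lower degree nearly attains its weighted norm at $0$. We move a nearby penalized maximum point to $0$ and apply $L$. The degree gives a lower bound for the result and the maximum gives an upper bound. The errors caused by corners of $\varphi$ need not be small as powers of the scale, so we choose a scale at which they are absorbed by a part of $\int\varphi\,d\mu$.

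\begin{proof}
Let $0<\beta\le\frac15$, to be fixed at the end, and set $\alpha=\beta/(n+2)$. All constants in this proof are independent of $\beta$ and of the parameters $\eta$ and $\gamma$.

\emph{Step 1: choice of scale.} For $\eta>0$ define the compact set
$$
\Xi_\eta=\{\xi\in\R^n\,;\ \scalar\xi x\le\varphi(x)+\eta\text{ for all }x\}\cup\{\xi\in\R^n\,;\ |\xi|\le\eta^\alpha\},
$$
and let
$$
\Delta(\eta)=\max_{\xi_1,\dots,\xi_n\in\Xi_\eta}|\det(\xi_1,\dots,\xi_n)|,\qquad G(\eta)=\eta^\alpha+\int_{\varphi\le\eta}\varphi\,d\mu.
$$
Both functions are increasing, and $G$ is finite by \eqref{Lq}. The quantity $\eta^{-\beta}\Delta(\eta)G(\eta)$ is bounded for $\eta\ge1$, and it is always at least $\eta^{-\alpha}$. So there are arbitrarily small $\eta\in2^{\mathbb Z}$ at which it is at least as large as at all larger points of $2^{\mathbb Z}$. For these $\eta$,
\begin{equation}\label{scale}
\Delta(R\eta)\le R^\beta\Delta(\eta),\qquad G(R\eta)\le R^\beta G(\eta),\qquad R=1,2,4,\dots.
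\end{equation}
From now on $\eta$ is such a number, and is sufficiently small.

\emph{Step 2: adapted coordinates.} Choose $\xi_1,\dots,\xi_n\in\Xi_\eta$ realizing $\Delta(\eta)$. Set $v_i(x)=\scalar{\xi_i}x/\eta$ and $v=(v_1,\dots,v_n)$. By Cramer's rule and \eqref{scale}, each $\xi\in\Xi_{R\eta}$ is a combination of the $\xi_i$ with coefficients of modulus $\le R^\beta$. Thus
\begin{equation}\label{cramer}
|\scalar\xi x|\le\sqrt n\,R^\beta\eta|v(x)|,\qquad\xi\in\Xi_{R\eta},\quad R=1,2,4,\dots.
\end{equation}
Taking $R=1$ and $|\xi|=\eta^\alpha$, and using that the $\xi_i$ are bounded, we get
\begin{equation}\label{comp}
|x|\le\sqrt n\,\eta^{1-\alpha}|v(x)|,\qquad|v(x)|\le C|x|/\eta.
\end{equation}

We claim that
\begin{equation}\label{lip}
\varphi(y)-\varphi(y-a)\le C\eta|v(a)|\big(1+|v(y)|\big)^{1/4},\qquad y,a\in\R^n.
\end{equation}
Let $\xi$ be a subgradient of $\varphi$ at $y$, and let $R\in\{1,2,4,\dots\}$ be minimal with $\scalar\xi y\le R\eta$. Since $\varphi(y)\ge0$ we have $\xi\in\Xi_{R\eta}$. If $R>1$, then \eqref{cramer} gives $R/2<\sqrt n\,R^\beta|v(y)|$. As $\beta/(1-\beta)\le\frac14$, we have $R^\beta\le C(1+|v(y)|)^{1/4}$ in all cases. The left side of \eqref{lip} is at most $\scalar\xi a$, so the claim follows from \eqref{cramer}.

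Next we estimate $I(v_i)$. If $|\xi_i|\le\eta^\alpha$, Lemma \ref{onesided} with $\kappa=1$ gives $\eta I(v_i)\le C\eta^\alpha$. Otherwise $\varphi\ge\eta(v_i-1)$, so on $\{v_i>2\}$ we have $\varphi>\eta$ and $\eta v_i\le2\varphi$. The case $\kappa=\frac12$ then gives
$$
\eta I(v_i)\le C\sqrt\eta+C\int_{\varphi>\eta}\sqrt{\eta\varphi}\,d\mu.
$$
On $\{2^j\eta<\varphi\le2^{j+1}\eta\}$ we have $\sqrt{\eta\varphi}\le2^{-j/2}\varphi$, and the integral of $\varphi$ over this set is at most $G(2^{j+1}\eta)-G(\eta)$. By \eqref{scale} we obtain in both cases
\begin{equation}\label{I}
\eta I(v_i)\le C\eta^\alpha+C\varepsilon_\beta G(\eta),\qquad\varepsilon_\beta=\sum_{j\ge0}2^{-j/2}\big(2^{(j+1)\beta}-1\big).
\end{equation}
Note that $\varepsilon_\beta\to0$ as $\beta\to0$.

\emph{Step 3: penalization.} Suppose that $\omega(\gamma)<\eta$. For large $m$ there is $p\in\PP^{(1-\gamma)S}_m$ with $\|p\|_m\le1$ and $|p(0)|\ge2e^{-m\eta}$. Set
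$$
P=\tfrac12\big(p^2+e^{2mq_0}\big),\qquad u=\frac1{2m}\log P,\qquad w=u-\psi_0.
$$
Then $P>0$ on $\R^n$, and for large $m$ we have $P\in\PP^S_k$ with $k\le2m(1-\gamma/2)$. Also $w(0)\ge-\eta$, and by \eqref{dec} we have $w\le\varphi$ on a fixed neighborhood of $K$ in $E$.

By \eqref{lip} there is $C_0$ with $\varphi\le C_0\eta$ on $\{|v|\le3\}$, and by \eqref{comp} this set shrinks to $0$ as $\eta\to0$. Set $C_1=C_0+1$, and let $a$ be a maximum point of $w-C_1\eta|v|^2$ on $E\cap\{|v|\le3\}$. Comparison with the value at $0$ gives
$$
w(a)\ge-\eta,\qquad|v(a)|\le1,\qquad|a|\le\sqrt n\,\eta^{1-\alpha}.
$$
Let $\tau(x)=a+x+\Lambda x$, with $\|\Lambda\|\le C|a|$, be the map given by movability. By \eqref{comp},
$$
|v(\Lambda x)|\le C\eta^{1-2\alpha}|v(x)|\le|v(x)|.
$$

Let $x\in K$. If $|v(x)|\le1$, then $\tau(x)\in E\cap\{|v|\le3\}$, so the choice of $a$ gives
\begin{equation}\label{near}
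w(\tau(x))-w(a)\le\eta\sum_it_iv_i(x)+4C_1\eta|v(x)|^2.
\end{equation}
Here the constants $t_i$ are defined by $\sum_it_iv_i(x)=2C_1\scalar{v(a)}{v(x+\Lambda x)}$, and they satisfy $|t_i|\le4C_1$.

If $|v(x)|>1$, we use $w(\tau(x))\le\varphi(\tau(x))\le\varphi(x+a)+C|a||x|$. By \eqref{lip} and the inequality $\eta^{1-\alpha}|x|\le\eta+\eta^{1-2\alpha}|x|^2$ we get
\begin{equation}\label{far}
w(\tau(x))-w(a)\le\varphi(x)+C\eta|v(x)|^{1/4}+C\eta^{1-2\alpha}|x|^2.
\end{equation}
When $\varphi(x)\le\eta$, the first term on the right is absorbed by the second. So \eqref{near} and \eqref{far} together give, on all of $K$,
\begin{multline}\label{both}
w\circ\tau-w(a)-\eta\sum_it_iv_i\one_{\{|v_i|\le1\}}\\
\le\varphi\one_{\{\varphi>\eta\}}+C\eta\sum_i\min\{v_i^2,|v_i|^{1/4}\}+C\eta^{1-2\alpha}|x|^2.
\end{multline}

\emph{Step 4: applying $L$.} By \eqref{near}, the function $w\circ\tau-w(a)-\eta\sum_it_iv_i$ satisfies the hypothesis of \eqref{Lmu}. Using the definition of $b(v_i)$, and then \eqref{both} and \eqref{I}, we obtain
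\begin{align*}
L(w\circ\tau)&\le\int_{\varphi>\eta}\varphi\,d\mu+C\eta\sum_iI(v_i)+C\eta^{1-2\alpha}\\
&\le\int\varphi\,d\mu-G(\eta)+C_2\varepsilon_\beta G(\eta)+C\eta^\alpha.
\end{align*}
On the other hand, $P\circ\tau\in\PP^S_k$ is positive, so $L(u\circ\tau)\ge-1+\gamma/2$ by Lemma \ref{HB}\,{\bf(b)}. Since $\|\psi_0\circ\tau-\psi_0\|_{\mathcal C^2}\le C|a|$, \eqref{Lq} gives
$$
L(w\circ\tau)\ge-1+\gamma/2-L\psi_0-C|a|\ge\int\varphi\,d\mu+\gamma/2-C\eta^{1-\alpha}.
$$

Fix $\beta$ so small that $C_2\varepsilon_\beta\le1$. The two bounds show that $\omega(\gamma)<\eta$ implies $\gamma\le C_3\eta^\alpha$. Hence $\omega(2C_3\eta^\alpha)\ge\eta$ for a sequence $\eta\to0$, and the proposition holds with $s=1/\alpha$.
\end{proof}

\section{Proof of the Weierstrass theorem}\label{s6}

\begin{proof}[Proof of Theorem \ref{local}]
We keep the normalization $x_0=0$ and $q(0)=0$. Assume {\bf(i)}, and take $k$ and $P$ from Corollary \ref{spare}. Then {\bf(iv)} holds with $\lambda=1-1/k$.

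The function $r=kq-\log P$ satisfies the hypotheses of Proposition \ref{approx}. Let $U$ correspond to $\delta=1/k_0$, and let $f$ be continuous with support in $U$ and $f(0)=1$. For each $i\in\{0,\dots,k-1\}$, the function $e^{iq}f$ on $K$ has a continuous extension with support in $U$. So there are $p_{i,j}\in\PP^S_j$ with $e^{-jr}p_{i,j}\to e^{iq}f$ uniformly on $K$ as $j\to\infty$. For $m=jk+i$ set $p_m=P^jp_{i,j}\in\PP^S_m$. Then
$$
e^{-mq}p_m=e^{-iq}e^{-jr}p_{i,j}\to f
$$
uniformly on $K$, and \eqref{K} gives {\bf(ii)}.

If {\bf(ii)} holds, Lemma \ref{SW} gives $f\in\A^S_{E,q}$ with $f(0)=\|f\|_E=1$. Normalizing its approximants gives {\bf(iii)}.

Each of {\bf(iii)} and {\bf(iv)} implies that $\omega(\gamma)=O(\gamma^s)$ for every $s$, the first by Proposition \ref{flat} and the second trivially. If $0$ is movable, Proposition \ref{gap} then gives {\bf(i)}.
\end{proof}

We now check the examples of movable points. Let $E$ be convex, and let $0$ be an interior point of $E$, or any point of $E$ if $E$ is a polyhedron. There is $\rho>0$ such that $\rho a/|a|\in E$ whenever $a\in E$ and $0<|a|<\rho$. The map $\tau(x)=a+(1-|a|/\rho)x$ sends $E$ into itself by convexity, and it preserves $\PP^S_m$ because $S$ is a lower set.

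Next let $x_0$ be a unit vector and let $E$ be the unit sphere or the unit ball. We take the rotation in the plane of $x_0$ and $a$ that sends $x_0$ to $a/|a|$, multiplied by $|a|$. This map preserves the total degree.

\begin{proof}[Proof of Theorem \ref{main}]
The weight is admissible for every $\lambda S$ with $0<\lambda<1$, so \eqref{SZ} identifies condition {\bf(iv)} with $x_0\in\Omega$. Every point of $E$ is movable. Hence, among the points where $q$ is finite, Theorem \ref{local} shows that $\Omega$, the set of norming points and $E\setminus Z$ coincide. A point where $q=+\infty$ belongs to none of the three. The theorem now follows from Lemma \ref{SW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kroo}]
Let $E$ be the unit sphere, $S=2\Sigma$ and $q=2\log\varrho$. Identify $E$ with $X$ by $x\mapsto x/\varrho(x)$. Multiplying its homogeneous parts by powers of $|x|^2$, we see that an even $p\in\PP^S_m$ agrees on $E$ with a homogeneous polynomial $h$ of degree $2m$. Then
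$$
e^{-mq(x)}p(x)=h\big(x/\varrho(x)\big),\qquad x\in E.
$$
Taking even parts shows that the limits in the theorem are the even elements of $\A^S_{E,q}$. By Theorem \ref{local} and Lemma \ref{SW}, these are the even continuous functions that vanish outside the set of norming points.

If a non-constant homogeneous $h$ attains its maximum modulus over $X$ at $x_0/\varrho(x_0)$, then $h^2$ shows that $x_0$ is norming. Conversely, let $x_0$ be norming. Corollary \ref{spare} gives $P$ of degree $\le2k-2$ with $0\le P\le\varrho^{2k}$ on $E$ and $P(x_0)=\varrho(x_0)^{2k}$. The even polynomial
$$
\tfrac12\big(1+\scalar x{x_0}\big)P(x)+\tfrac12\big(1-\scalar x{x_0}\big)P(-x)
$$
has the same two properties and has degree $\le2k$. It therefore gives a homogeneous polynomial of degree $2k$ with maximum modulus at $x_0/\varrho(x_0)$. This proves the first statement.

Now let $\varrho$ be a norm. Near $x_0\in E$, the function $\log\varrho$ is the supremum of $\log\scalar\xi x$ over the $\xi$ in the dual unit ball with $\scalar\xi{x_0}\ge\frac12\varrho(x_0)$. These functions have uniformly bounded second derivatives near $x_0$, so $\log\varrho$ is semiconvex. At every point of $X$ a supporting linear functional attains its maximum modulus. Hence every even continuous function on $X$ is a uniform limit of homogeneous polynomials $h_{2m}$.

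An odd continuous function $f$ equals $\sum_jx_j\,(x_jf/|x|^2)$, where the second factors are even. It is therefore a uniform limit of homogeneous polynomials $h_{2m+1}$. Splitting a function into its even and odd parts completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{radial}]
Both $Q$ and $q$ are convex and grow at least linearly, so Theorem \ref{main} applies to them. By Totik \cite{T00} and \cite{ST}, Chapter VI, the limits for $Q$ are the continuous functions on $\R$ that vanish outside $]-a,a[$. Hence $]-a,a[$ is the set of norming points for $Q$.

If $x_0$ is norming for $q$, restriction to a line through $0$ and $x_0$ shows that $\|x_0\|$ is norming for $Q$. Conversely, suppose that $|p|\le e^{mQ}$ on $\R$ with equality at $\|x_0\|$, where $\deg p\le m$. Choose $\xi$ of dual norm $1$ with $\scalar\xi{x_0}=\|x_0\|$. Then $|p(\scalar\xi x)|\le e^{mQ(\|x\|)}$ on $\R^n$, with equality at $x_0$. Thus $\Omega=\{\|x\|<a\}$.
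\end{proof}

\end{document}
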